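\documentclass[11pt,twoside]{article}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\newenvironment{p}{\par\smallskip\noindent\textit{\textbf{Proof:}}~}
{\hfill\rule{2.1mm}{2.1mm}\par\medskip}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\newtheorem{theo}{Theorem}
\newcommand{\remark}{\smallbreak\noindent{\bf Remark:~}}

\begin{document}
\title{Existence and uniqueness for the two-dimensional free boundary
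Euler equations with bounded vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Yudovich's theorem, locally in time, to a planar drop of perfect
incompressible fluid with a free boundary and no surface tension.
Under the Taylor sign condition, we construct a solution when the initial
vorticity is merely bounded. The vorticity may be discontinuous up to the free
boundary, and the velocity need not be Lipschitz.
We then show that this solution is unique and stable in a much larger class.
The construction rests on a priori estimates with loss of regularity for the
surface waves, which are carried by a log-Lipschitz vector field.
\end{abstract}

\section{Introduction and main results}

We consider a two-dimensional drop of perfect incompressible fluid surrounded
by vacuum. Its motion obeys the free boundary Euler equations
\begin{equation}\label{eq:euler}
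\begin{cases}
\pa_tu+u\cdot\nabla u+\nabla P=0,\qquad \dive u=0&\text{in }\Omega_t,\\
P=0&\text{on }\Gamma_t,\\
\Gamma_t\text{ moves with normal velocity }u\cdot\nu.
\end{cases}
\end{equation}
The unknowns are the velocity $u$, the pressure $P$ and the bounded simply
connected domain $\Omega_t\subset\R^2$, with boundary $\Gamma_t$ and outer unit
normal $\nu$. The pair $(\Omega_0,u_0)$ is prescribed. A constant gravity may be
added, since it disappears in a freely falling frame.
At each time, the pressure is the solution of $-\Delta P=\tr(\nabla u)^2$ which
vanishes on $\Gamma_t$. We impose the Taylor sign condition
\begin{equation}\label{eq:taylor}
a:=-\nu\cdot\nabla P>0\quad\text{on the boundary,}
\end{equation}
as the problem is known to be ill-posed when $a$ is negative \cite{Ebin}.
\smallbreak
The vorticity $\omega=\curl u$ is transported by the flow. In a \emph{fixed}
smooth domain, this leads to Yudovich's theorem \cite{Y}: any bounded vorticity
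generates a unique solution. It is natural to ask whether this survives, at
least for a short time, when the boundary is free.

For regular data, the Cauchy problem is well understood. We refer to Wu
\cite{Wu} for irrotational waves, and to \cite{CL,Lin,CS,SZ,WZZZ} for flows with
vorticity. The lowest regularity known to us for a general vorticity is reached
in the following result of Ifrim, Pineau, Tataru and Taylor \cite{IPTT}, which
we quote in dimension two.

\begin{theo}[\cite{IPTT}]\label{th:smooth}
Let $N>2$, let $\Gamma_0$ be of class $H^N$ and let $u_0\in H^N(\Omega_0)$ be
divergence free and satisfy \eqref{eq:taylor}. Then \eqref{eq:euler} has a unique
maximal solution on an interval $[0,T^*[$, with the same regularity and with
$a>0$. If $T^*$ is finite then, for any $\mu>0$, one of the following properties
fails on $[0,T^*[$:
\begin{itemize}
\item $a$ has a positive lower bound;
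\item there is $\delta>0$ such that $\Gamma_t\cap B(x,\delta)$ is connected for
all $t$ and $x\in\Gamma_t$;
\item $\|u\|_{C^{1/2+\mu}}+\|\Gamma_t\|_{C^{1,\mu}}$ is bounded and
$\|u\|_{W^{1,\infty}}+\|\Gamma_t\|_{C^{1,1/2}}$ is integrable.
\end{itemize}
\end{theo}
Here the vorticity is H\"older continuous. The uniqueness theorem of \cite{IPTT}
needs less, but still requires a Lipschitz velocity. Rougher waves have been
constructed in the irrotational case \cite{ABZ,Ai}. Singular vorticities have been
treated when they stay away from the surface, as point vortices do
\cite{Su,SSW}, or when the wave is steady \cite{CSt}. To our knowledge, both
existence and uniqueness were open for a vorticity which is only bounded.
\medbreak
Our purpose is to settle these two questions. We work with the following notion
of solution.

\begin{defi}\label{d:sol}
Let $Q=\{(t,x):0<t<T,\ x\in\Omega_t\}$. We call $(\Omega,u,P)$ a solution on
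$[0,T]$ if $\Gamma_t=X(t,\T)$ for some $X\in C^1([0,T]\times\T)$ such that each
$X(t,\cdot)$ is an embedding, if $u\in C(\overline Q)\cap H^1(Q)$ and
$\nabla P\in L^\infty(Q)$, and if \eqref{eq:euler} holds almost everywhere.
\end{defi}

Let $\pa_\Gamma$ be the derivative with respect to counterclockwise arclength.
The tangential component of $\pa_\Gamma u$ is the rate $\sigma$ at which the
boundary is stretched. For a bounded vorticity, it is in general a mere
distribution in $B^0_{\infty,\infty}$, and we shall assume nothing about it. Our
hypothesis bears on the other component,
$$
r:=-\nu\cdot\pa_\Gamma u,
$$
which is the rate at which the tangent rotates.

Two obstacles have to be overcome. First, the waves on $\Gamma_t$ are convected
by a field which is not Lipschitz. At frequency $2^q$, the energy method then
gives a growth rate of order $q$, so it does not close in a fixed Sobolev space.
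We handle this with the idea that Danchin and Paicu \cite{DP} used for the
Boussinesq system, and which goes back to Bahouri and Chemin \cite{BC} (see also
\cite{CoL}). They multiply the $q$-th dyadic block by $2^{-\e_q(t)}$, where
$\e_q'$ is a large multiple of the sum of the Lipschitz norms of the blocks of
the velocity below frequency $2^q$. This weight absorbs the convection terms, at
the price of a regularity index which decreases with time.

Second, the vorticity forces the waves through terms which are almost half a
derivative too rough. We shall see that the material derivatives of these terms
are essentially no rougher than the terms themselves, so that they can be
incorporated in the unknown. We obtain:

\begin{theo}\label{th:existence}
Let $s_0:=2-\frac1{100}$ and $s_0<s<2$. Let $\Omega_0$ be bounded by a $C^1$
Jordan curve $\Gamma_0$ and let $u_0\in H^1(\Omega_0)$ be divergence free. Assume
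that
\begin{equation}\label{eq:data}
\omega_0\in L^\infty(\Omega_0),\qquad \nu_0\in H^{s-1}(\Gamma_0),\qquad
r_0\in H^{s-\frac32}(\Gamma_0),
\end{equation}
and that \eqref{eq:taylor} holds initially. Then there exist $T,L>0$ with
$s-L\sqrt T>s_0$, and a solution of \eqref{eq:euler} on $[0,T]$ with these data,
such that $a$ has a positive lower bound,
$\|\omega(t)\|_{L^\infty}\leq\|\omega_0\|_{L^\infty}$,
$$
\nu(t)\in H^{s'-1}(\Gamma_t)\quad\text{and}\quad r(t)\in H^{s'-\frac32}(\Gamma_t)
\quad\text{whenever}\quad s_0\leq s'<s-L\sqrt t,
$$
and
$$
\int_0^T\Bigl(\|\nu\|_{C^{1/2}(\Gamma_t)}
+\sup_{2\leq p<\infty}p^{-1}\|\nabla u\|_{L^p(\Omega_t)}\Bigr)^8dt<\infty.
$$
\end{theo}
\remark
The product defining $r_0$ makes sense in $H^{-1/2}$ because $s-1>\frac12$, and
Lemma \ref{l:elliptic} below shows that the initial pressure is $C^1$ up to the
boundary. The solution satisfies the assumptions again at each time, with a
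smaller $s$. We do not prove that this loss really occurs, and the value of $s_0$
is not meant to be optimal. What matters is that $s_0<2$: with a bounded
vorticity, we control just under one derivative of $a$, even if $\Gamma_0$ is
smooth. To go below $s=2$ we use the dispersion of the waves, as Alazard, Burq
and Zuily \cite{ABZ} did for irrotational flows.
\medbreak
Uniqueness requires comparing fluids which occupy different domains. We combine
Yudovich's argument with a relative energy in which the pressure measures the
distance between the domains. Neither a bound on the vorticity nor the Taylor
condition is needed for the second solution.

\begin{theo}\label{th:uniqueness}
In Theorem \ref{th:existence}, one may choose $T$ so that $(\Omega,u,P)$ is the
only solution on $[0,T]$ with data $(\Omega_0,u_0)$, in the sense of Definition
\ref{d:sol}.

Moreover, there is a $C^1$ neighborhood $\mathcal N$ of $\Gamma_0$, containing the
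curves $\Gamma_t$ in its interior, with the following property. For any solution
$(\wt\Omega,\wt u,\wt P)$, the quantity
$$
\mathrm d(t):=\|u1_{\Omega_t}-\wt u1_{\wt\Omega_t}\|_{L^2(\R^2)}^2
+|\Omega_t\triangle\wt\Omega_t|
$$
satisfies $\mathrm d(t)\leq C\,\mathrm d(0)^\vartheta$ for $t\leq T$, as long as
$\wt\Gamma_t$ stays in $\mathcal N$. The positive constants $C$ and $\vartheta$
depend only on $(\Omega_0,u_0)$, $\|\wt u\|_{L^\infty}$ and
$\|\nabla\wt P\|_{L^\infty}$.
\end{theo}

If $\Gamma_0$ is smooth, then
$r_0=-\pa_\Gamma(u_0\cdot\nu_0)+u_0\cdot\pa_\Gamma\nu_0$ and the last term belongs
to $H^{1/2}$. The two theorems thus give the free boundary version of Yudovich's
result:

\begin{theo}\label{th:yudovich}
Let $\Omega_0$ be a smooth bounded simply connected domain. Let
$u_0\in H^1(\Omega_0)$ be divergence free, with $\curl u_0\in L^\infty(\Omega_0)$
and $u_0\cdot\nu_0\in H^{3/2}(\Gamma_0)$, and assume \eqref{eq:taylor} initially.
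Then \eqref{eq:euler} has a unique solution on some interval $[0,T]$ with $T>0$,
and its vorticity is bounded.
\end{theo}
\remark
Every bounded function is the vorticity of some admissible $u_0$. Indeed, let
$\psi\in H^1_0(\Omega_0)$ solve $\Delta\psi=\omega_0$, and take
$u_0=\nabla^\perp\psi+k(x_1,-x_2)$ with $\nabla^\perp=(-\pa_2,\pa_1)$. Then
$\tr(\nabla u_0)^2=2k^2+O(k)$ in $L^4$, and Hopf's lemma gives \eqref{eq:taylor}
for large $k$. In particular, vortex patches of arbitrary shape may touch the
free boundary.
\medbreak
Section \ref{s:tools} gathers the functional spaces and the elliptic estimates.
Theorem \ref{th:existence} is proved in section \ref{s:existence} and Theorem
\ref{th:uniqueness} in section \ref{s:uniqueness}. The proofs of two linear
lemmas are given in the appendix.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Tools and functional spaces}\label{s:tools}

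From now on $\e:=\frac1{100}$ and $s\in\,]2-\e,2[$ is fixed. We identify $\R^2$
with $\mathbb C$, write $\zeta=\rho e^{i\alpha}$ for the points of the unit disc
$\D$, and identify $\pa\D$ with $\T=\R/2\pi\mathbb Z$. The notation $\|\cdot\|_p$
is reserved for the norm of $L^p(\T)$, and $\langle f\rangle$ is the mean value of
$f$ on $\T$.

\subsection{Besov spaces on the circle}

Let $\chi:\R\to[0,1]$ be smooth, even, equal to $1$ on $[-\frac34,\frac34]$ and
supported in $[-\frac43,\frac43]$. With $D=-i\pa_\alpha$, we set
$S_q=\chi(2^{-q}D)$, $\Delta_{-1}=S_0$ and $\Delta_q=S_{q+1}-S_q$ for $q\geq0$.

\begin{defi}
For $\kappa\in\R$ and $1\leq p\leq\infty$, the spaces $B^\kappa_{p,\infty}$ and
$\cB^\kappa_{\log}$ of distributions on $\T$ are defined by the norms
$$
\|f\|_{B^\kappa_{p,\infty}}=\sup_{q\geq-1}2^{q\kappa}\|\Delta_qf\|_p,\qquad
\|f\|_{\cB^\kappa_{\log}}=\sup_{q\geq-1}\frac{2^{q\kappa}}{q+2}\|\Delta_qf\|_2.
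$$
We abbreviate $\cB^\kappa=B^\kappa_{2,\infty}$ and
$C_*^\kappa=B^\kappa_{\infty,\infty}$.
\end{defi}
Thus $C_*^\kappa$ is the H\"older space if $0<\kappa<1$, and $C^1_*$ is the Zygmund
class. We have $H^\kappa\subset\cB^\kappa\subset H^{\kappa'}$ for $\kappa'<\kappa$.
By Bernstein's inequality,
$$
\cB^\kappa\subset C_*^{\kappa-\frac12},\qquad
\cB^{1-\e}_{\log}\subset C_*^{1/3},\qquad \cB^{\frac12-\e}\subset L^{16}.
$$
The Hilbert transform $H=-i\sgn D$ is bounded on $B^\kappa_{p,\infty}$ and on
$\cB^\kappa_{\log}$, and $H\pa_\alpha=|D|$. If $f$ is holomorphic in $\D$ and
$f(0)$ is real, then $\re f=f(0)-H\im f$ on $\T$.

\subsection{Products, commutators and dispersion}

The next facts follow from Bony's decomposition and from the characterization of
Besov spaces by differences (see \cite[Chap.~2]{BCD}). They will be used without
further mention.

\begin{pro}
(i) If $|\kappa|<\mu$, multiplication by a function of $C_*^\mu$ is bounded on
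$B^\kappa_{p,\infty}$.\\
(ii) If $\kappa>\frac12$ and $0\leq\kappa'\leq\kappa$, multiplication by a function
of $\cB^\kappa$ is bounded on $\cB^{\kappa'}$ and on $\cB^\kappa_{\log}$.\\
(iii) If $0<\kappa<1$, the spaces $B^\kappa_{p,\infty}$ and $H^\kappa$ are stable
under left composition with Lipschitz functions and under bi-Lipschitz changes of
variable.
\end{pro}

For $\psi\in C_c^\infty(\R)$ and $\frac1p=\frac1{p_1}+\frac1{p_2}$, writing
$\psi(D/\lambda)$ as a convolution gives
\begin{equation}\label{eq:com}
\|[\psi(D/\lambda),f]g\|_p\leq C\lambda^{-1}\|f_\alpha\|_{p_1}\|g\|_{p_2}.
\end{equation}
The following two lemmas are proved in the appendix.

\begin{lem}\label{l:com}
Let $\psi\in C_c^\infty(\R)$, $0<\mu\leq1$ and $1-\mu<\kappa<1$. For $q\geq5$ and
$\lambda=2^q$,
$$
\|\psi(D/\lambda)(bf_\alpha)-S_{q-5}b\;\psi(D/\lambda)f_\alpha\|_p
\leq Cq\lambda^{1-\mu-\kappa}\|b\|_{C^\mu_*}\|f\|_{B^\kappa_{p,\infty}},
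$$
with $C$ locally uniform with respect to $\kappa$.
\end{lem}

\begin{lem}\label{l:disp}
Let $q\geq5$, $\lambda=2^q$, and let $V(t)\geq1$ satisfy $\int_0^TV\leq1$. Let $v$
and $c$ be smooth real functions on $[0,T]\times\T$ such that
$C_0^{-1}\leq c\leq C_0$ and
$$
q^{-1}\|v_\alpha\|_\infty+\lambda^{-\frac12}\|c_\alpha\|_\infty
+\|c_t+vc_\alpha\|_\infty\leq C_0V.
$$
Let $z$ be smooth, with Fourier modes in $\{\lambda/2\leq|n|\leq3\lambda\}$, and
assume that for some constant $E$ we have, on $[0,T]$,
$$
\|z\|_2\leq E,\qquad \|z_t+vz_\alpha+ic|D|^{\frac12}z\|_2\leq qVE.
$$
Then $\|z\|_{L^4(0,T;L^\infty)}\leq C\lambda^{\frac12-\frac1{24}}E$, where $C$
depends only on $C_0$.
\end{lem}

\subsection{Potentials in the disc}

The Cauchy transform
$\cK f(\zeta)=\frac1\pi\int_\D\frac{f(\zeta')}{\zeta-\zeta'}\,d\zeta'$ (integrals
over $\D$ are taken with respect to area) satisfies $\pa_{\bar\zeta}\cK f=f$ in
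$\D$. It maps $C^\e(\overline\D)$ to $C^{1,\e}(\overline\D)$, and
\begin{equation}\label{eq:cauchy}
\|\cK f\|_{W^{1,p}(\D)}\leq Cp\|f\|_{L^p(\D)}\quad(2\leq p<\infty),\qquad
\|\cK f\|_{C^1_*(\T)}\leq C\|f\|_{L^\infty(\D)}.
\end{equation}
These are the classical Schauder, Calder\'on--Zygmund and Zygmund estimates for
the gradient of a Newtonian potential (see \cite{Vek,BCD}).

If $f$ is holomorphic in $\D$, then
$\|\Delta_qf(\rho\,\cdot)\|_p\leq C(1+2^q(1-\rho))^{-2}\|\Delta_qf\|_p$. Summing
over $q$, we get for $0<\mu<1$
\begin{equation}\label{eq:holo}
\|f(\rho\,\cdot)\|_p\leq C\|f\|_{B^0_{p,\infty}}\log\frac2{1-\rho},\qquad
\|f(\rho\,\cdot)\|_p\leq C_\mu\|f\|_{B^{-\mu}_{p,\infty}}(1-\rho)^{-\mu}.
\end{equation}

Lastly, if $-\Delta\Pi=f$ in $\D$ and $\Pi=0$ on $\T$, then
$-\pa_\rho\Pi=\cS f$ on $\T$, where
$$
\cS f(\xi):=\int_\D\cP(\zeta,\xi)f(\zeta)\,d\zeta,\qquad
\cP(\zeta,\xi):=\frac1{2\pi}\re\frac{\xi+\zeta}{\xi-\zeta},\qquad|\xi|=1.
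$$
The $n$-th Fourier coefficient of $\cS f$ is
$\int_0^1\rho^{|n|}\hat f(\rho,n)\rho\,d\rho$. Hence
\begin{equation}\label{eq:S}
\|\Delta_q\cS f\|_2\leq C\int_0^1e^{-2^{q-1}(1-\rho)}\|f(\rho\,\cdot)\|_2\,\rho\,d\rho
\leq C2^{-q(1-\frac1p)}\|f\|_{L^p(\D)}\qquad(p\geq2).
\end{equation}

\subsection{Conformal variables and elliptic estimates}

Time plays no role in this subsection. Let $(\Omega,u)$ have the regularity
required of the data in Theorem \ref{th:existence}, and fix $z_*\in\Omega$. Let
$Z:\D\to\Omega$ be the conformal map such that $Z(0)=z_*$ and $Z'(0)>0$. As
$\Gamma$ is $C^{1,1/3}$, the Kellogg--Warschawski theorem \cite[Chap.~3]{Pom}
ensures that $Z$ is a $C^1$ diffeomorphism up to the boundary. We write
$\log Z'=\tau+i\theta$ with $\theta(0)=0$. On $\T$,
$$
\nu\circ Z=e^{i(\alpha+\theta)},\qquad Z_\alpha=ie^\tau\,\nu\circ Z,\qquad
\tau=\langle\tau\rangle-H\theta.
$$
In particular $\theta$ has the Sobolev regularity of $\nu$. We still write
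$\nu,a,r,\sigma$ for the compositions of these functions with $Z$, and we set
$$
U=u\circ Z,\qquad\Pi=P\circ Z,\qquad J=-2\det\nabla U,\qquad A=ae^\tau.
$$
The function $A$ is the analogue of the quantity $A_1$ of \cite{Wu}. Since
$\tr(\nabla u)^2=-2\det\nabla u$, we have
\begin{equation}\label{eq:static}
\pa_{\bar\zeta}\overline U=-\tfrac i2\,\overline{Z'}\,\omega\circ Z,\qquad
-\Delta\Pi=J,\qquad A=\cS J,\qquad \frac{U_\alpha}{Z_\alpha}=\sigma+ir.
\end{equation}
The quantity which will govern the loss of regularity is
$$
W:=1+\|\theta\|_{C_*^{1/2}}+\|r\|_{C_*^\e}.
$$

\begin{lem}\label{l:elliptic}
There are constants $C$ and $C_p$ depending only on $s$, on a bound for
$\|\tau\|_\infty+\|\theta\|_{\cB^{1-\e}}+\|r\|_{\cB^{1/2-\e}}
+\|\omega\|_{L^\infty}+\|u\|_{L^2}$, and on $p$ for the second one, such that
\begin{equation}\label{eq:ell1}
\|U\|_{W^{1,16}(\D)}+\|\sigma\|_{B^0_{16,\infty}}+\|\Pi\|_{W^{2,8}(\D)}
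+\|A\|_{C_*^{3/4}}+\|A\|_{\cB^{s/2}}\leq C,
\end{equation}
and, for $2\leq p<\infty$,
\begin{gather}
\|U\|_{C^1_*(\T)}+\|\sigma\|_{C^0_*}+p^{-1}\|\nabla U\|_{L^p(\D)}\leq CW,\qquad
\|\Pi\|_{W^{2,p}(\D)}\leq C_pW^2,\label{eq:ell2}\\
\|\nabla U\|_{L^\infty(\D)}\leq
CW\log\bigl(e+\|\omega\circ Z\|_{C^\e(\overline\D)}\bigr).\label{eq:ell3}
\end{gather}
\end{lem}
\begin{p}
The functions $\tau$, $Z'$ and $1/Z'$ are bounded in $C^{1/3}(\overline\D)$. Write
$\overline U=w+h$ with $w=\cK(-\frac i2\overline{Z'}\omega\circ Z)$, so that $h$ is
holomorphic. On $\T$ we have $\overline U_\alpha Z_\alpha=e^{2\tau}(\sigma-ir)$ and
$h_\alpha Z_\alpha=-\zeta^2h'Z'$. Taking imaginary parts, and using that
$\zeta^2h'Z'$ is holomorphic and vanishes at the origin, we find
\begin{equation}\label{eq:h}
\zeta^2h'Z'=(i-H)F,\qquad F:=e^{2\tau}r+\im(w_\alpha Z_\alpha).
\end{equation}
By \eqref{eq:cauchy}, $w_\alpha$ is bounded in $C^0_*$. For $p=16$ and $p=\infty$,
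it follows from \eqref{eq:h} and \eqref{eq:holo} that
\begin{equation}\label{eq:h2}
\|h'\|_{B^0_{p,\infty}}\leq C(1+\|r\|_p),\qquad
\|h'(\rho\,\cdot)\|_p\leq C(1+\|r\|_p)\log\frac2{1-\rho}\cdotp
\end{equation}
The $L^p(\D)$ norm of the logarithm is $O(p)$. Together with \eqref{eq:cauchy},
this gives the bounds on $U$ and $\sigma$ in \eqref{eq:ell1} and \eqref{eq:ell2}.
Those on $\Pi$ follow by elliptic regularity, and
$W^{1,8}(\D)\subset C^{3/4}(\overline\D)$ gives the first bound on $A$. For the
second one, we insert $|J|\leq C(|\nabla w|^2+|h'|^2)$ in \eqref{eq:S}. The
contribution of $w$ is at most $C_p2^{-q(1-1/p)}$ for every finite $p$. That of
$h$ is at most $C(q+2)^22^{-q}$, by \eqref{eq:h2} with $p=16$. This suffices since
$s/2<1$.

Finally, Schauder's estimate and \eqref{eq:h} give
$\|\nabla U\|_{C^\e}\leq C(W+\|\omega\circ Z\|_{C^\e})$. Averaging over discs of
radius $e^{-p}$, we have
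$\|\nabla U\|_{L^\infty}\leq C\|\nabla U\|_{L^p}+Ce^{-\e p}\|\nabla U\|_{C^\e}$.
The choice $\e p=\log(e+\|\omega\circ Z\|_{C^\e})$ yields \eqref{eq:ell3}.
\end{p}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Existence of solutions with bounded vorticity}\label{s:existence}

We prove Theorem \ref{th:existence} in four steps:
\begin{enumerate}
\item derive, for smooth solutions, a system on $\T$ for $\log a$ and $r$;
\item prove estimates with loss of regularity for that system;
\item control $W$ by dispersion, and deduce a lower bound for the lifespan;
\item smooth out the data and use compactness.
\end{enumerate}
In the first three steps, we consider a $C^\infty$ solution on $[0,T]$ such that
$a>0$ and such that a fixed point $z_*$ belongs to every $\Omega_t$. The map $Z$ is
then smooth on $[0,T]\times\overline\D$. We set
$$
\ell=\log a=\log A-\tau,\qquad\gamma=ae^{-\tau}=Ae^{-2\tau},
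$$
and we let $R\geq1$ be such that, at time $t=0$,
\begin{equation}\label{eq:R}
\|\tau\|_\infty+\|\ell\|_\infty+\|\theta\|_{\cB^{s-1}}+\|r\|_{\cB^{s-3/2}}
+\|\omega\|_{L^\infty}+\|u\|_{L^2}+\mathrm{Lip}(Z^{-1})\leq R.
\end{equation}
Given $M,K\geq1$, to be chosen later, we introduce the decreasing index
$$
\kappa=\kappa(t):=s-1-K\int_0^tW^4\,dt'
$$
and we make the following bootstrap assumption on $[0,T]$:
\begin{equation}\label{eq:H}
\|\tau\|_\infty+\|\ell\|_\infty\leq2R,\qquad
\|\theta\|_{\cB^{\kappa}}+\|r\|_{\cB^{\kappa-1/2}}\leq M,\qquad\kappa\geq1-\e.
\end{equation}
It implies that $T\leq\int_0^TW^4\leq1/K$. As $\|u\|_{L^2}$ and
$\|\omega\|_{L^\infty}$ are conserved, Lemma \ref{l:elliptic} applies at each
time. In particular,
\begin{equation}\label{eq:coef}
\|(\tau,\ell,\gamma,\gamma^{-1},\sqrt\gamma)\|_{\cB^\kappa}\leq C,\qquad
\|(\gamma,\sqrt\gamma)\|_{C_*^{1/2}}\leq CW.
\end{equation}
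Here and below, $C$ depends on $s$, $R$ and $M$, but \emph{not on $K$ or $T$}.

\subsection{The equations on the free boundary}

In the disc, the material derivative becomes $D_t=\pa_t+B\cdot\nabla$ with
$B=(U-Z_t)/Z'$, and
\begin{equation}\label{eq:disc}
D_tZ=U,\qquad D_tU=-\nabla\Pi/\overline{Z'}.
\end{equation}
The last line of \eqref{eq:euler} means that $B=i\zeta b$ on $\T$, with $b$ real.
So $D_t=\pa_t+b\pa_\alpha$ and $D_tU=a\nu$ on $\T$. Differentiating with respect
to $\alpha$, we get
$$
D_t\log Z_\alpha=\frac{U_\alpha}{Z_\alpha}-b_\alpha,\qquad
D_t\frac{U_\alpha}{Z_\alpha}+\Bigl(\frac{U_\alpha}{Z_\alpha}\Bigr)^2
=\frac{(a\nu)_\alpha}{Z_\alpha}=\gamma(1+\theta_\alpha-i\ell_\alpha).
$$
The real and imaginary parts of these identities read
\begin{gather}
D_t\tau=\sigma-b_\alpha,\qquad D_t\theta=r-b,\label{eq:kin}\\
D_tr=-\gamma\ell_\alpha-2\sigma r,\qquad
D_t\sigma+b_\alpha\sigma=r^2-\sigma D_t\tau+\gamma(1+\theta_\alpha).\label{eq:dyn}
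\end{gather}
We need to complete the equation for $r$ with an equation for $\ell$. We begin
with the regularity of the transport field.

\begin{lem}\label{l:b}
For all $0<\mu<1$, we have
$$
\|b\|_{C_*^{7/8}}+\|(B,Z_t)\|_{L^\infty(\D)}
+\Bigl|\frac d{dt}\langle\tau\rangle\Bigr|\leq C,\qquad
\|b\|_{C^1_*}\leq CW,\qquad\|B\|_{C^{1-\mu}(\overline\D)}\leq C_\mu W.
$$
\end{lem}
\begin{p}
The function $g=Z_t/(\zeta Z')$ is holomorphic,
$g(0)=\frac d{dt}\langle\tau\rangle$ is real, and
\begin{equation}\label{eq:g}
g+ib=\bar\zeta U/Z'\quad\text{on }\T.
\end{equation}
This bounds $g(0)$ and $\langle b\rangle$, and shows that $ib$ and
$\bar\zeta U/Z'$ have the same negative Fourier modes. Since $1/Z'$ has no
negative mode, neither has $\Delta_q(S_{q-2}(\bar\zeta U)/Z')$ for $q\geq2$. As $b$
is real, we infer that
$$
\|\Delta_qb\|_\infty\leq C\|(1-S_{q-2})(\bar\zeta U)\|_\infty.
$$
The bounds on $b$ now follow from Lemma \ref{l:elliptic}. Then $g$ is bounded by
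the maximum principle, hence so are $Z_t$ and $B$. Finally
$\pa_{\bar\zeta}B=\pa_{\bar\zeta}U/Z'$. By \eqref{eq:cauchy} and \eqref{eq:ell2},
the norm of $\cK(\pa_{\bar\zeta}B)$ in $C^{1-\mu}(\overline\D)$ is at most
$C_\mu W$. The same holds for $B-\cK(\pa_{\bar\zeta}B)$, because this function is
holomorphic and its boundary value satisfies that bound.
\end{p}

Although $A$ is only known to have slightly less than one derivative, its
material derivative is, up to a logarithm, as regular as $\theta$.

\begin{lem}\label{l:A}
We have $\|D_tA\|_{\cB^\kappa_{\log}}\leq CW^3$.
\end{lem}
\begin{p}
Let $\dot J=\pa_tJ+\dive(BJ)$. Since $J$ is a Jacobian determinant,
$$
\dot J=-2\det(\nabla D_tU^1,\nabla U^2)-2\det(\nabla U^1,\nabla D_tU^2).
$$
Hence \eqref{eq:disc} and \eqref{eq:ell1} give
$|\dot J|\leq C|\nabla U|(|\nabla^2\Pi|+|Z''|)$. In the formula $A=\cS J$, let
$\xi$ and $\zeta$ both move with the flow of $B$, and differentiate in time under
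the integral sign. This gives
$$
D_tA=\cS\dot J+\int_\D\dot\cP(\zeta,\cdot)J(\zeta)\,d\zeta,\qquad
\dot\cP(\zeta,\xi)=\frac1\pi\re\frac{\xi B(\zeta)-\zeta B(\xi)}{(\xi-\zeta)^2}\cdotp
$$
The differentiation is licit because $\dot\cP=O(|\xi-\zeta|^{-1})$ for smooth $B$.

Fix $\mu>0$ and $p_0<\infty$ with $\mu+2/p_0\leq2-s$. By Lemma \ref{l:b}, we have
$|\dot\cP|\leq CW|\xi-\zeta|^{-1-\mu}$ and
$$
|\dot\cP(\zeta,\xi)-\dot\cP(\zeta,\xi')|\leq CW|\xi-\xi'|^{1-\mu}|\xi-\zeta|^{-2}
\quad\text{if }|\xi-\zeta|\geq2|\xi-\xi'|.
$$
So the norm of $\dot\cP(\cdot,\xi)-\dot\cP(\cdot,\xi')$ in $L^{p_0'}(\D)$ is at most
$CW|\xi-\xi'|^{1-\mu-2/p_0}$. Since $\|J\|_{L^{p_0}}\leq CW^2$, the term containing
$\dot\cP$ is bounded by $CW^3$ in $C_*^{s-1}$, hence in $\cB^\kappa$.

We estimate $\cS\dot J$ by \eqref{eq:S}. The function $|\nabla U||\nabla^2\Pi|$ has
norm at most $CW^3$ in $L^{p_0}$, so it contributes at most $CW^32^{-q\kappa}$.
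Next, $Z''$ is bounded in $\cB^{\kappa-1}\subset C_*^{\kappa-3/2}$. By
\eqref{eq:holo} and interpolation between $L^2$ and $L^\infty$, we have, uniformly
for $p\geq4$,
$$
\|Z''(\rho\,\cdot)\|_{2p/(p-2)}\leq C(1-\rho)^{\kappa-1-\frac1p}.
$$
H\"older's inequality in $\alpha$, then in $\rho$, bounds the contribution of
$|\nabla U||Z''|$ by
$$
C\|\nabla U\|_{L^p(\D)}
\bigl\|e^{-2^{q-1}(1-\rho)}(1-\rho)^{\kappa-1-\frac1p}\bigr\|_{L^{p'}(0,1)}
\leq CpW2^{-q\kappa}2^{2q/p}.
$$
We conclude by taking $p=q+5$.
\end{p}

\begin{pro}\label{p:ell}
We have $\|D_t\tau\|_{C_*^\e}\leq CW$ and
$$
\|D_t\ell-Hr\|_{\cB^\kappa_{\log}}+\|D_t\ell\|_\infty\leq CW^3.
$$
\end{pro}
\begin{p}
From $\tau=\langle\tau\rangle-H\theta$ and \eqref{eq:kin}, we get
$$
D_t\tau+Hr=\frac d{dt}\langle\tau\rangle+Hb+H(b\theta_\alpha)-bH\theta_\alpha.
$$
By Lemma \ref{l:com} with $\mu=1$, for $q\geq5$ both $\Delta_qH(b\theta_\alpha)$ and
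$\Delta_q(bH\theta_\alpha)$ are equal to $S_{q-5}b\,\Delta_qH\theta_\alpha$ up to an
error of size $CqW2^{-q\kappa}$ in $L^2$. The blocks with $q<5$ are bounded by the
product laws. Thus $\|D_t\tau+Hr\|_{\cB^\kappa_{\log}}\leq CW$. It remains to write
$D_t\ell=A^{-1}D_tA-D_t\tau$, and to use Lemma \ref{l:A}, the embedding
$\cB^\kappa_{\log}\subset C_*^{1/3}$ and the bound $\|Hr\|_{C_*^\e}\leq CW$.
\end{p}

\subsection{A priori estimates with loss of regularity}

We have reached the dispersive system $D_t\ell\simeq Hr$,
$D_tr=-\gamma\ell_\alpha-2\sigma r$. Its last term is only in $C^0_*$, whereas we
need it in $\cB^{\kappa-1/2}_{\log}$. We remove its bad part by a correction of
normal form type, which exploits the second equation of \eqref{eq:dyn}.

Let $f=r/\gamma$, and let $\beta$ be the primitive of
$\sigma-\langle\sigma\rangle$ with zero mean. For $q\geq5$, we write
$\lambda=2^q$, $S=S_{q-5}$, $r_q=\Delta_qr$ and similarly for
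$\ell,\theta,\sigma,\beta$. We set
\begin{gather*}
v=Sb,\qquad c=S\sqrt\gamma,\qquad\cD=\pa_t+v\pa_\alpha,\qquad
y=\ell_q+2(Sf)\beta_q,\\
z_q=cy+i|D|^{-\frac12}Hr_q,\qquad z_q^0=cH\theta_q+i|D|^{-\frac12}Hr_q.
\end{gather*}
The operator $S$ keeps only modes with $|n|\leq\lambda/24$. So $y$, $z_q$ and
$\cD r_q+c^2y_\alpha$ have their modes in $\{\lambda/2\leq|n|\leq3\lambda\}$.

\begin{pro}\label{p:z}
For $q\geq5$, we have
\begin{gather}
q^{-1}\|v_\alpha\|_\infty+\lambda^{-\frac12}\|c_\alpha\|_\infty\leq CW,\qquad
\|\cD c\|_\infty\leq CW^3,\label{eq:vc}\\
\|z_q-z_q^0\|_2\leq C\lambda^{-s/2},\qquad
\|z_q-z_q^0\|_\infty\leq C\lambda^{-3/4},\label{eq:zz}\\
\|\cD z_q+ic|D|^{\frac12}z_q\|_2\leq CqW^4\lambda^{-\kappa}.\label{eq:z}
\end{gather}
\end{pro}
\begin{p}
We write $O(X)$ for a function whose $L^2$ norm is at most $CX$. If $\Psi$ is
$\Delta_q$ or $S$, Lemmas \ref{l:com} and \ref{l:b} give, for
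$\frac13\leq\kappa'\leq s-1$,
\begin{equation}\label{eq:DD}
\|\cD\Psi\phi-\Psi D_t\phi\|_p\leq
CqW\lambda^{-\kappa'}\|\phi\|_{B^{\kappa'}_{p,\infty}}.
\end{equation}
The first bound of \eqref{eq:vc} comes from Lemma \ref{l:b} and \eqref{eq:coef}.
The second one comes from Proposition \ref{p:ell} and from \eqref{eq:DD} with
$\phi=\sqrt\gamma$, $p=\infty$ and $\kappa'=\frac13$. Next,
$$
z_q-z_q^0=c\bigl(\Delta_q\log A+2(Sf)\beta_q\bigr),\qquad
\|Sf\|_{16}\leq C,\qquad\|\beta_q\|_{16}\leq C\lambda^{-1}.
$$
So \eqref{eq:zz} follows from \eqref{eq:ell1} and Bernstein's inequality. We also
note that $y=O(\lambda^{-\kappa})$ and
$$
\|f\|_{\cB^{\kappa-1/2}}+\|\beta\|_{\cB^\kappa}\leq C,\qquad
\|f\|_{C_*^\e}+\|\sigma_q\|_\infty+\lambda\|\beta_q\|_\infty
+\lambda^{\frac12}\|c^2-\gamma\|_\infty\leq CW.
$$

\noindent\emph{Equation for $r_q$.}
Inequality \eqref{eq:DD}, and Lemma \ref{l:com} with $\mu=\frac12$, give
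$$
\cD r_q=\Delta_qD_tr+O(qW\lambda^{\frac12-\kappa}),\qquad
\Delta_q(\gamma\ell_\alpha)=c^2\pa_\alpha\ell_q+O(qW\lambda^{\frac12-\kappa}).
$$
With $\wt\sigma=\sum_{|j-q|\leq2}\Delta_j\sigma$, we split
$$
\Delta_q(\sigma r)=(Sr)\sigma_q+[\Delta_q,Sr]\wt\sigma
+\sum_{j\geq q-5}\Delta_q(S_{j+10}\sigma\,\Delta_jr).
$$
The commutator is $O(W\lambda^{\frac12-\kappa})$, by \eqref{eq:com} with $p_1=2$ and
$p_2=\infty$. The $j$-th term of the sum is $O((j+1)W2^{j(\frac12-\kappa)})$.
Therefore, by \eqref{eq:dyn},
$$
\cD r_q+c^2\pa_\alpha\ell_q+2(Sr)\sigma_q=O(qW\lambda^{\frac12-\kappa}).
$$
Now $y_\alpha=\pa_\alpha\ell_q+2(Sf)\sigma_q+O(W\lambda^{\frac12-\kappa})$, and both
$c^2Sf$ and $Sr$ are equal to $r+O(W\lambda^{\frac12-\kappa})$. We obtain
\begin{equation}\label{eq:rq}
\cD r_q+c^2y_\alpha=O(qW^2\lambda^{\frac12-\kappa}).
\end{equation}

\noindent\emph{Equation for $y$.}
By Proposition \ref{p:ell} and \eqref{eq:DD}, we have
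$\cD\ell_q=Hr_q+O(qW^3\lambda^{-\kappa})$. As for the correction, \eqref{eq:dyn}
gives
\begin{align*}
\pa_\alpha D_t\beta+\frac d{dt}\langle\sigma\rangle
&=r^2-\sigma D_t\tau+\gamma(1+\theta_\alpha)-\langle\sigma\rangle b_\alpha,\\
D_tf&=-\ell_\alpha-2\sigma f-f(D_t\ell-D_t\tau).
\end{align*}
The terms $\sigma D_t\tau$, $\langle\sigma\rangle b_\alpha$ and $\sigma f$ are
bounded by $CW^2$ in $C^0_*$. The terms $r^2$ and $f(D_t\ell-D_t\tau)$ are $O(1)$
and $O(W^3)$. The other two are bounded in $\cB^{\kappa-1}$. The two right-hand
sides are thus bounded in $\cB^{\kappa-1}$ by $CW^2$ and $CW^3$ respectively. Using
\eqref{eq:DD} and $\kappa\leq s-1<1$, we get
$$
\cD\beta_q=O(qW^2\lambda^{-\kappa}),\qquad\cD Sf=O(W^3\lambda^{1-\kappa}).
$$
Since $\|Sf\|_\infty+\lambda\|\beta_q\|_\infty\leq CW$, it follows that
\begin{equation}\label{eq:y}
\cD y-Hr_q=O(qW^4\lambda^{-\kappa}).
\end{equation}

\noindent\emph{Equation for $z_q$.}
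We have
$$
\cD z_q=(\cD c)y+c\,\cD y+i|D|^{-\frac12}H\cD r_q
+i[v,|D|^{-\frac12}H]\pa_\alpha r_q.
$$
All the multipliers below act on functions with modes in
$\{\lambda/4\leq|n|\leq4\lambda\}$, so \eqref{eq:com} applies to them. With
\eqref{eq:vc}, it shows that the last term is $O(qW\lambda^{-\kappa})$ and that
$$
|D|^{-\frac12}H(c^2y_\alpha)=c^2|D|^{\frac12}y+O(W\lambda^{-\kappa})
=c|D|^{\frac12}(cy)+O(W\lambda^{-\kappa}).
$$
Besides, $(\cD c)y=O(W^3\lambda^{-\kappa})$. By \eqref{eq:rq} and \eqref{eq:y},
$$
\cD z_q=cHr_q-ic|D|^{\frac12}(cy)+O(qW^4\lambda^{-\kappa}),
$$
which is \eqref{eq:z}.
\end{p}

The error in \eqref{eq:z} exceeds the size of $z_q$ by a single power of $q$. The
weight $2^{q\kappa(t)}=2^{q(s-1)-\e_q(t)}$, with $\e_q(t)=qK\int_0^tW^4$, is
designed to absorb exactly such an error.

\begin{pro}\label{p:loss}
One can choose $M\geq2R$ and $K\geq1$, depending only on $s$ and $R$, so that
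\eqref{eq:H} implies
$$
\|\tau\|_\infty+\|\ell\|_\infty\leq\frac{3R}2\quad\text{and}\quad
\|\theta\|_{\cB^\kappa}+\|r\|_{\cB^{\kappa-1/2}}\leq\frac M2\quad\text{on }[0,T].
$$
\end{pro}
\begin{p}
Let $e_q=\|\theta_q\|_2+2^{-q/2}\|r_q\|_2$. We have
$e^{-R}\leq\sqrt\gamma\leq e^R$, $\|c-\sqrt\gamma\|_\infty\leq C\lambda^{-1/3}$ and
$s/2>s-1$. So there is $q_0=q_0(s,R,M)\geq5$ such that, for $q\geq q_0$,
\begin{equation}\label{eq:q0}
\tfrac12e^{-R}\leq c\leq2e^R,\qquad\|z_q-z_q^0\|_2\leq2^{-q(s-1)}.
\end{equation}
Separating the real and imaginary parts of $z_q^0$, we then have
$C_R^{-1}e_q\leq\|z_q^0\|_2\leq C_Re_q$, where $C_R\geq2$ depends only on $R$.

Take the $L^2$ product of $\cD z_q+ic|D|^{1/2}z_q$ with $z_q$. By \eqref{eq:vc} and
\eqref{eq:com}, the convection term and the commutator $[c,|D|^{1/2}]$ contribute
at most $CqW\|z_q\|_2^2$. Since $\|z_q\|_2\leq C2^{-q\kappa}$, \eqref{eq:z} gives
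$$
\|z_q(t)\|_2\leq\|z_q(0)\|_2+C\int_0^tqW^42^{-q\kappa}\,dt'.
$$
By the definition of $\kappa$, the integrand is the time derivative of
$(K\log2)^{-1}2^{-q\kappa}$. Therefore
$$
2^{q\kappa(t)}\|z_q(t)\|_2\leq2^{q(s-1)}\|z_q(0)\|_2+C/K,
$$
and so $2^{q\kappa}e_q\leq C_R(C_RR+2+C/K)$ for $q\geq q_0$.

For the low frequencies, \eqref{eq:kin}, \eqref{eq:dyn} and the bound on $b$ in
$C_*^{7/8}$ show that $\|(\theta_t,r_t)\|_{\cB^{-1}}\leq CW^2$. As
$\int_0^TW^4\leq1/K$, we get $2^{q\kappa}e_q\leq2R+C/K$ for $q<q_0$. Likewise,
integrating the bounds of Proposition \ref{p:ell} along the flow of $b$ gives
$\|\tau\|_\infty+\|\ell\|_\infty\leq R+C/K$. We take $M=4C_R(C_RR+3)$, which fixes
the constants $C$, and then $K\geq2C$.
\end{p}

\subsection{A lower bound for the lifespan}

The numbers $M$ and $K$ are now fixed. It remains to keep $\kappa$ above $1-\e$.
Sobolev embedding just fails to control $W$, and dispersion makes up the
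difference.

\begin{pro}\label{p:W}
Assumption \eqref{eq:H} implies that $\|W\|_{L^8(0,T)}\leq C$.
\end{pro}
\begin{p}
Let $X_q=2^{q/2}\|\theta_q\|_\infty+\|r_q\|_\infty$. By Bernstein's inequality,
$X_q\leq C2^{q\e}$. For $q\geq q_0$, Proposition \ref{p:z} and \eqref{eq:q0} allow
us to apply Lemma \ref{l:disp} to $z_q$, with $V=W^4$ and $E=C\lambda^{\e-1}$.
Since
$$
X_q\leq C\lambda^{\frac12}\|z_q^0\|_\infty
\leq C\lambda^{\frac12}\|z_q\|_\infty+C\lambda^{-\frac14},
$$
we get $\|X_q\|_{L^4(0,T)}\leq C\lambda^{\e-\frac1{24}}$. By interpolation,
$\|X_q\|_{L^8(0,T)}\leq C\lambda^{\e-\frac1{48}}$. The result follows from
$W\leq1+C\sum_q2^{q\e}X_q$ and $2\e<\frac1{48}$.
\end{p}

\begin{pro}\label{p:life}
There exist $T_0,L>0$ depending only on $s$ and $R$, with $s-L\sqrt{T_0}>s_0$, such
that for smooth data satisfying \eqref{eq:taylor} and \eqref{eq:R}, the smooth
solution exists on $[0,T_0]$. On this interval it satisfies \eqref{eq:H} and
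\begin{equation}\label{eq:life}
\kappa(t)\geq s-1-L\sqrt t,\qquad
\|Z(t)-Z(0)\|_{C^1(\overline\D)}\leq Ct^{\frac14},\qquad
\mathrm{Lip}(Z^{-1})\leq2R.
\end{equation}
\end{pro}
\begin{p}
By the continuation criterion of Theorem \ref{th:smooth}, the lifespan $T^*$ does
not depend on $N$, so the solution is $C^\infty$ on $[0,T^*[$. As long as
$z_*\in\Omega_t$ and \eqref{eq:H} holds, Proposition \ref{p:W} and the
Cauchy--Schwarz inequality give the first bound of \eqref{eq:life}. The second one
is obtained by interpolation between $\|Z_t\|_{L^\infty}\leq C$ and
$\|Z-z_*\|_{C^{1,1/3}}\leq C$. We choose $T_0$ so small that it implies the third
one and that $s-L\sqrt{T_0}>s_0$. With Proposition \ref{p:loss}, all the
inequalities of \eqref{eq:H} are then strictly improved. Moreover $\Omega_t$
contains $B(z_*,\frac14e^{-2R})$ by Koebe's theorem. By continuity, \eqref{eq:H}
and \eqref{eq:life} hold for all $t\leq T_0$ such that $t<T^*$.

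Suppose that $T^*\leq T_0$. On $[0,T^*[$ we have $a\geq e^{-2R}$, the maps $Z$ are
uniformly bi-Lipschitz and bounded in $C^{1,1/3}$, the velocity is bounded in
$C^{7/8}$, and $\|\Gamma_t\|_{C^{1,1/2}}\leq CW$. Let
$Y(t)=1+\int_0^t\|\nabla u\|_{L^\infty}$. Since $\omega$ is transported, we have
$\|\omega(t)\|_{C^\e}\leq\|\omega_0\|_{C^\e}e^{CY}$. Then \eqref{eq:ell3} gives
$Y'\leq C'WY$, where $C'$ also depends on $\|\omega_0\|_{C^\e}$. Hence $Y$ is
bounded. All the properties listed in Theorem \ref{th:smooth} hold, which is a
contradiction.
\end{p}

\subsection{Proof of Theorem \ref{th:existence}}\label{ss:limit}

Let $Z_0,U_0,w_0,h_0,F_0$ be associated with the data as in Lemma
\ref{l:elliptic} and its proof. To smooth out the data while keeping $r$ under
control, we regularize $Z_0$, $\omega_0$ and $r_0$, and we rebuild the velocity
from \eqref{eq:h}.

Let $Z^m(\zeta)=Z_0((1-2^{-m})\zeta)$ for $m\geq1$. Then $Z^m\to Z_0$ in
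$C^{1,1/4}(\overline\D)$, and $\tau^m$, $\theta^m$ are bounded in $H^{s-1}$. Choose
real functions $\varpi^m\in C_c^\infty(\D)$ with
$|\varpi^m|\leq\|\omega_0\|_{L^\infty}$ and $\varpi^m\to\omega_0\circ Z_0$ almost
everywhere. Set
$$
w^m=\cK\bigl(-\tfrac i2\overline{(Z^m)'}\varpi^m\bigr),\qquad
F^m=e^{2\tau^m}S_mr_0+\im(w^m_\alpha Z^m_\alpha).
$$
Let $\mathbb P$ be the projector which removes the Fourier modes $0$ and $\pm1$.
Define the holomorphic function $h^m$ by
$$
\zeta^2(h^m)'(Z^m)'=(i-H)\mathbb PF^m,\qquad h^m(0)=h_0(0),
$$
and let $\overline{U^m}=w^m+h^m$. The field $U^m\circ(Z^m)^{-1}$ is smooth and
divergence free in the smooth domain $Z^m(\D)$, with vorticity
$\varpi^m\circ(Z^m)^{-1}$. By \eqref{eq:h}, its rotation rate is
$$
r^m=S_mr_0-e^{-2\tau^m}(1-\mathbb P)F^m.
$$
Since $F^m$ is bounded in $B^0_{16,\infty}$, the sequence $r^m$ is bounded in
$\cB^{s-3/2}$. Next, $w^m\to w_0$ in $W^{1,16}(\D)$, hence in $C^{7/8}$, so that
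$F^m\to F_0=\mathbb PF_0$ as distributions. Thus $(h^m)'\to h_0'$ locally uniformly
in $\D$, and also in $L^{16}(\D)$ by \eqref{eq:h2}. It follows that $U^m\to U_0$ in
$W^{1,16}(\D)$ and that the Taylor coefficients converge uniformly. So, for large
$m$, these data satisfy \eqref{eq:taylor} and \eqref{eq:R} with a common $R$.
\smallbreak
We keep the superscript $m$ for the solutions given by Proposition \ref{p:life} on
$[0,T]$, where $T\leq T_0$. Uniformly in $t$ and $m$, the functions $Z^m$, $Z^m_t$,
$U^m$ and $\Pi^m$ are bounded in $C^{1,1/3}$, $L^\infty$, $W^{1,16}$ and $W^{2,8}$
respectively. By \eqref{eq:disc} and Lemma \ref{l:b}, $U^m_t$ is bounded in
$L^{16}$. Ascoli's theorem provides a subsequence such that
$$
Z^m\to Z\ \text{ in }C([0,T];C^{1,1/4}(\overline\D)),\qquad
U^m\to U\ \text{ in }C([0,T];C^{4/5}(\overline\D)).
$$
The real part of \eqref{eq:g} shows that $g^m$ converges in
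$C([0,T];C^{1/4}(\overline\D))$. Hence $Z^m\to Z$ in
$C^1([0,T]\times\overline\D)$ and $B^m\to B$ uniformly. By the weak continuity of
Jacobians, for every $t$ the sequence $\Pi^m(t)$ converges weakly in $W^{2,8}$,
hence strongly in $C^1$, to the pressure associated with $U(t)$.

We may thus pass to the limit in \eqref{eq:disc}, in \eqref{eq:static} and in the
boundary conditions. Note that $U^m_\alpha/Z^m_\alpha$ converges as a distribution,
because $\frac14>\frac15$. Each $Z(t)$ is bi-Lipschitz, so $\Omega_t=Z(t,\D)$,
$u=U\circ Z^{-1}$ and $P=\Pi\circ Z^{-1}$ define a solution. The properties stated
in the theorem follow from \eqref{eq:H}, \eqref{eq:life}, \eqref{eq:ell2} and
Proposition \ref{p:W}, by lower semicontinuity of the norms and Fatou's lemma.
\hfill\rule{2.1mm}{2.1mm}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Uniqueness}\label{s:uniqueness}

We start with an informal description of the argument. Extend $u$ and $P$ slightly
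outside $\Omega_t$. By the Taylor condition, $P$ behaves like the signed distance
to $\Gamma_t$. Hence
\begin{equation}\label{eq:rel}
\cR(t):=\frac12\int_{\wt\Omega_t}|\wt u-u|^2\,dx
+\int(1_{\Omega_t}-1_{\wt\Omega_t})P\,dx
\end{equation}
controls both the difference of the velocities and the gap between the boundaries.
This functional is a relative energy in the sense of Dafermos \cite{Daf}. It is a
bulk variant of the distance introduced in \cite{IPTT}, where the pressures are
compared on the boundary of $\Omega_t\cap\wt\Omega_t$. Volumes weighted by the
distance to an interface also appear in \cite{FH}.

We shall find that $\cR$ grows at a rate given by $|\nabla u|$ and $|D_tP/P|$,
where now $D_t=\pa_t+u\cdot\nabla$. Neither is known to be bounded, but their $L^p$
norms are $O(p)$, and this is what Yudovich's argument requires. To justify the
computations, we compare $(\wt\Omega,\wt u,\wt P)$ with the smooth solutions of
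subsection \ref{ss:limit} rather than with their limit.

\subsection{Estimates near the free boundary}

Let $(\Omega,u,P)$ be one of these smooth solutions. All the constants below are
independent of $m$. As $Z$ is bi-Lipschitz and
$\nabla P\circ Z=\nabla\Pi/\overline{Z'}$, Lemma \ref{l:elliptic} gives
\begin{equation}\label{eq:eul}
\|u\|_{W^{1,16}}+\|\nabla P\|_{C^{1/3}}\leq C,\qquad
p^{-1}\|\nabla u\|_{L^p}+\|\nabla P\|_{C^{1/2}}\leq CW.
\end{equation}
Let $\varphi(\delta)=\delta\log(e+1/\delta)$. Morrey's inequality with
$p=4\log(e+1/|x-x'|)$ yields
\begin{equation}\label{eq:LL}
|u(x)-u(x')|\leq CW\varphi(|x-x'|).
\end{equation}

\begin{lem}\label{l:DtP}
In $\Omega_t$, we have $|D_tP(x)|\leq C\varphi(\mathrm{dist}(x,\Gamma_t))$.
\end{lem}
\begin{p}
The function $D_tP$ vanishes on $\Gamma_t$. Apply $D_t$ to
$-\Delta P=\tr(\nabla u)^2$. Since $D_t\nabla u=-\nabla^2P-(\nabla u)^2$,
$\tr(\nabla u)^3=0$ and $\Delta u=\nabla^\perp\omega$, we get, for any constant
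vector $k$,
$$
\Delta D_tP=4\nabla u:\nabla^2P+\Delta u\cdot\nabla P
=\dive\bigl(4((\nabla P-k)\cdot\nabla)u-\omega\nabla^\perp P\bigr).
$$
Fix $x$, take $k=\nabla P(x)$ and let $\delta=\mathrm{dist}(x,\Gamma_t)$. The
gradient in $\zeta'$ of the Green function of $\D$ has modulus
$(1-|\zeta|^2)/(2\pi|\zeta-\zeta'||1-\bar\zeta\zeta'|)$. Transferring it to
$\Omega_t$ by $Z$ and using \eqref{eq:eul}, we obtain
$$
|D_tP(x)|\leq C\int_{\Omega_t}
\frac{\delta\,\bigl(1+|x-x'|^{\frac13}|\nabla u(x')|\bigr)}
{|x-x'|(\delta+|x-x'|)}\,dx'
\leq C\varphi(\delta)+C\delta\|\nabla u\|_{L^{16}},
$$
because $|x|^{-5/3}$ is locally in $L^{16/15}$.
\end{p}

Let $\Gamma_*$ be obtained by mollifying the $C^{1,1/3}$ initial curve $\Gamma_0$ of
Theorem \ref{th:existence} at a small scale $d$. It lies within $Cd^{4/3}$ of
$\Gamma_0$, the tangents differ by $O(d^{1/3})$, and its curvature is
$O(d^{-2/3})$. So arclength $y$ on $\Gamma_*$ and signed distance $n$ to
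$\Gamma_*$ are smooth, almost isometric coordinates in the collar $\{|n|<4d\}$. We
let $\mathcal N$ be the set of $C^1$ graphs $n=\eta(y)$ with $|\eta|\leq d$ and
$|\eta_y|\leq1$.

If $\Gamma_t\in\mathcal N$, then $\pa_nP\leq-a/2$ on $\Gamma_t$. In view of
\eqref{eq:eul}, we can fix $d$ so small that $\pa_nP\leq-\frac14e^{-2R}$ in the
part of the collar which lies in $\Omega_t$. Constants may depend on $d$ from now
on. By \eqref{eq:life}, we can then reduce $T$ so that, for large $m$ and
$t\leq T$, the curve $\Gamma_t$ is a graph $n=\eta(t,y)$ with
\begin{equation}\label{eq:half}
|\eta|\leq d/2,\qquad|\eta_y|\leq1/2.
\end{equation}
The last line of \eqref{eq:euler} gives $|\eta_t|\leq C$.

For $x=(y,n)$, let $\delta=n-\eta(t,y)$. If $\delta>0$ and $n\leq d$, we set
$$
x^*=(y,\eta-\delta),\qquad u(t,x)=u(t,x^*),\qquad P(t,x)=-P(t,x^*).
$$
The extended functions are Lipschitz in $(t,x)$, and we still have
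$\|\nabla u\|_{L^p}\leq CpW$.

\begin{lem}\label{l:ext}
For $|n|\leq d$ and $\delta\neq0$, we have $C^{-1}\leq-P/\delta\leq C$ and
$|D_tP|\leq CW\varphi(|\delta|)$. If moreover $\delta>0$, then
$$
|D_tu+\nabla P|(x)\leq CW\delta^{\frac12}\bigl(1+|\nabla u|(x^*)\bigr).
$$
\end{lem}
\begin{p}
The first claim follows from the bounds on $\pa_nP$, and the second one is Lemma
\ref{l:DtP} when $\delta<0$. Let $\delta>0$ and $x^0=(y,\eta)$. The first order
derivatives of the map $(t,x)\mapsto x^*$ are bounded, and they are Lipschitz with
respect to $n$ for fixed $(t,y)$. This map is the identity on the moving boundary,
to which $D_t$ is tangent, so $D_tx^*=u$ at $x^0$. Using \eqref{eq:LL}, we find
that $\mathcal E:=D_tx^*-u(x^*)$ satisfies
$$
|\mathcal E(x)|\leq C\delta+C|u(x^*)-u(x^0)|\leq CW\varphi(\delta).
$$
By the chain rule,
$$
D_tP(x)=-(D_tP)(x^*)-\mathcal E\cdot\nabla P(x^*),\qquad
D_tu(x)=-\nabla P(x^*)+(\mathcal E\cdot\nabla)u(x^*).
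$$
The first identity gives the bound on $D_tP$. Next, the tangential derivative and
the $n$-derivative of the extended pressure are continuous across $\Gamma_t$. So
the limit at $x^0$ of $\nabla P(x)=-(\nabla x^*)^T\nabla P(x^*)$ is the interior
value $\nabla P(x^0)$. With \eqref{eq:eul}, this gives
$|\nabla P(x)-\nabla P(x^*)|\leq CW\delta^{1/2}$, and the second identity yields
the last claim.
\end{p}

\subsection{Proof of Theorem \ref{th:uniqueness}}

Let $(\wt\Omega,\wt u,\wt P)$ be any solution. We work on a time interval, starting
at $0$, on which $\wt\Gamma_t=\{n=\wt\eta(t,y)\}$ belongs to $\mathcal N$. Constants
may now depend on $\|\wt u\|_{L^\infty}$ and $\|\nabla\wt P\|_{L^\infty}$. Set
$$
w=\wt u-u,\qquad
G=|w|^21_{\wt\Omega_t}+|\wt\eta-\eta|\,1_{\Omega_t\triangle\wt\Omega_t}.
$$
The function $G$ is bounded. By Lemma \ref{l:ext}, the last term of \eqref{eq:rel}
is comparable to $\int|\wt\eta-\eta|^2dy$. Consequently,
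\begin{equation}\label{eq:equiv}
C^{-1}\cR\leq\int G\,dx\leq C\cR,\qquad
C^{-1}\cR\leq\mathrm d\leq C\cR^{\frac12}.
\end{equation}
The regularity required in Definition \ref{d:sol} is enough to apply the transport
formula on $\wt\Omega_t$. It gives
\begin{align*}
\frac12\frac d{dt}\int_{\wt\Omega_t}|w|^2
&=-\int_{\wt\Omega_t}w\cdot\bigl(\nabla\wt P+D_tu+w\cdot\nabla u\bigr),\\
\frac d{dt}\int(1_{\Omega_t}-1_{\wt\Omega_t})P
&=\int(1_{\Omega_t}-1_{\wt\Omega_t})D_tP-\int_{\wt\Omega_t}w\cdot\nabla P.
\end{align*}
We add these identities and integrate by parts in the term containing $\wt P$. As
$\dive u$ and $D_tu+\nabla P$ vanish in $\Omega_t$, we get
$$
\cR'=-\int_{\wt\Omega_t}w\cdot(w\cdot\nabla u)
-\int_{\wt\Omega_t\setminus\Omega_t}
\bigl(\wt P\dive u+w\cdot(D_tu+\nabla P)\bigr)
+\int(1_{\Omega_t}-1_{\wt\Omega_t})D_tP.
$$
On $\Omega_t\triangle\wt\Omega_t$ we have $|\delta|\leq|\wt\eta-\eta|\leq G$. On
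$\wt\Omega_t\setminus\Omega_t$ we have in addition $|w|\delta^{1/2}\leq G$, and
$|\wt P|\leq C|\wt\eta-\eta|$ because $\wt P$ vanishes on $\wt\Gamma_t$. Lemma
\ref{l:ext} thus gives $\cR'\leq CW\int\Phi G$, where
$$
\Phi=1+|\nabla u|+|\nabla u|(x^*)1_{\wt\Omega_t\setminus\Omega_t}
+\log(e+1/|\delta|)1_{\Omega_t\triangle\wt\Omega_t}.
$$
The norm of $\Phi$ in $L^p(\Omega_t\cup\wt\Omega_t)$ is at most $CpW$. By H\"older's
inequality and \eqref{eq:equiv},
$$
\cR'\leq CW^2p\,\cR^{1-\frac1p}\quad\text{for all }p\geq2.
$$
Let $C_1$ be an upper bound for $\cR+1$, let $0<\iota<1$, and take
$p(t)=2+\log\frac{C_1}{\cR(t)+\iota}$. Then $(\cR+\iota)^{-1/p}\leq e$, so that
$p'\geq-CW^2p$. As $\int_0^TW^2\leq1$, we obtain $p(t)\geq2\vartheta p(0)$ for some
$\vartheta>0$. Letting $\iota$ tend to $0$ gives
$\cR(t)\leq C\cR(0)^{2\vartheta}$. By \eqref{eq:equiv},
$$
\mathrm d(t)\leq C\,\mathrm d(0)^\vartheta.
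$$
The constants do not depend on $m$, so this inequality also holds for the solution
of Theorem \ref{th:existence}.

If the two solutions have the same data, they therefore coincide as long as
$\wt\Gamma_t$ stays in $\mathcal N$. During that time $\wt\Gamma_t=\Gamma_t$
satisfies \eqref{eq:half}, so it lies in the interior of $\mathcal N$. Since
$\wt\Gamma_t$ depends continuously on $t$ in the $C^1$ topology, the domains and
the velocities coincide on the whole interval $[0,T]$. So do the pressures, by
\eqref{eq:euler}.
\hfill\rule{2.1mm}{2.1mm}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Appendix}

We prove here the two linear lemmas of section \ref{s:tools}. The first one is a
variant of the commutator estimates of \cite{BC,DP}.
\medbreak\noindent\textit{\textbf{Proof of Lemma \ref{l:com}:}}
We may assume that $b$ and $f$ have norm $1$. Let $\Psi=\psi(D/\lambda)$ and
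$v=S_{q-5}b$. Then $\|b-v\|_\infty\leq C\lambda^{-\mu}$ and
$\|v_\alpha\|_\infty\leq Cq\lambda^{1-\mu}$. The function to be estimated is the sum
over $j\geq-1$ of
$$
I_j=[\Psi,v]\Delta_jf_\alpha+\Psi\bigl((b-v)\Delta_jf_\alpha\bigr).
$$
By \eqref{eq:com}, $\|I_j\|_p\leq Cq\lambda^{-\mu}2^{j(1-\kappa)}$. We use this for
$j\leq q+j_0$, where $j_0$ is large and depends only on $\psi$. If $j>q+j_0$, then
$\Psi$ annihilates $\Delta_jf_\alpha$ and $S_{j-3}b\,\Delta_jf_\alpha$. So
$I_j=\Psi((b-S_{j-3}b)\Delta_jf_\alpha)$ and
$\|I_j\|_p\leq C2^{j(1-\mu-\kappa)}$. Since $1-\mu<\kappa<1$, summation gives the
result.\hfill\rule{2.1mm}{2.1mm}
\medbreak
For the second lemma we work on time intervals whose length depends on the
frequency, a device due to Bahouri and Chemin \cite{BC2} and Tataru \cite{Tat}.
The gain of $\frac1{24}$ derivative is the one obtained in \cite{ABZ} for
irrotational waves.
\medbreak\noindent\textit{\textbf{Proof of Lemma \ref{l:disp}:}}
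By Bernstein's inequality, we may assume that $q$ is large. Let
$\Psi=\psi(D/\lambda)$, where $\psi$ is smooth, real, equal to $1$ on
$\{\frac12\leq|\xi|\leq3\}$ and supported in $\{\frac14\leq|\xi|\leq4\}$. Let
$\Lambda=\lambda^{1/2}\psi_1(D/\lambda)$, where $\psi_1\in C_c^\infty$ equals
$|\xi|^{1/2}$ on the latter set.

By Poisson's formula, the kernel of $e^{-it\Lambda}\Psi^2$ is
$$
\frac\lambda{2\pi}\sum_{k\in\mathbb Z}\int\psi^2(\xi)
e^{i\lambda\xi(\alpha+2\pi k)-it\lambda^{1/2}|\xi|^{1/2}}d\xi.
$$
Let $|\alpha|\leq\pi$ and $|t|\leq C_0$. Two integrations by parts bound the terms
with $k\neq0$ by $C\lambda^{-1}k^{-2}$. Van der Corput's lemma bounds the term
$k=0$ by $C\lambda^{3/4}|t|^{-1/2}$. The $TT^*$ argument and the
Hardy--Littlewood--Sobolev inequality then give
\begin{equation}\label{eq:free}
\|e^{-it\Lambda}\Psi\phi\|_{L^4(0,C_0;L^\infty)}\leq C\lambda^{\frac38}\|\phi\|_2.
\end{equation}

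Split $[0,T]$ into at most $2\lambda^{1/3}$ intervals $I=[t_0,t_1]$ such that
$|I|\leq\int_IV\leq\lambda^{-1/3}$. On such an interval, the flow of $v$ and its
inverse have Lipschitz constant at most $\exp(C_0q\lambda^{-1/3})\leq C$. At time
$t_0$, take a smooth partition of unity $(\chi_j)$ of $\T$, subordinate to arcs of
length about $\lambda^{-5/6}$ with bounded overlap, and such that
$|\pa_\alpha\chi_j|\leq C\lambda^{5/6}$. Transport it by the flow of $v$. These
properties persist on $I$.

Let $\alpha_j(t)$ be a trajectory of $v$ in the support of $\chi_j$, and let
$c_j=c(t_0,\alpha_j(t_0))$. Along this trajectory, $c$ varies by at most
$C\lambda^{-1/3}$. Hence, on the support of $\chi_j(t)$,
$$
|v-\alpha_j'|\leq CqV\lambda^{-\frac56},\qquad|c-c_j|\leq CV\lambda^{-\frac13}.
$$
Set $F=z_t+vz_\alpha+ic\Lambda z$. We have
$(\pa_t+\alpha_j'\pa_\alpha+ic_j\Lambda)(\chi_jz)=F_j$, with
$$
F_j=\chi_jF+(\alpha_j'-v)\pa_\alpha(\chi_jz)+i(c_j-c)\chi_j\Lambda z
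+ic_j[\Lambda,\chi_j]z.
$$
We use the bounded overlap for the first three terms. For the last one, we use
\eqref{eq:com} for the $\ell^2$-valued Lipschitz function $(\chi_j)_j$. This gives
$$
\Bigl(\sum_j\|F_j\|_2^2\Bigr)^{\frac12}
\leq C\bigl(qV+qV\lambda^{\frac16}+V\lambda^{\frac16}+\lambda^{\frac13}\bigr)E
\leq CV\lambda^{\frac13}E.
$$
The integral of the right-hand side over $I$ is at most $CE$. The term
$\alpha_j'\pa_\alpha$ is removed by a translation. So \eqref{eq:free}, Duhamel's
formula and Minkowski's inequality yield
$$
\Bigl(\sum_j\|\Psi(\chi_jz)\|_{L^4(I;L^\infty)}^2\Bigr)^{\frac12}
\leq C\lambda^{\frac38}E.
$$
Finally, $\chi_jz=\Psi(\chi_jz)+[\chi_j,\Psi]z$, and \eqref{eq:com} gives
$$
\|z\|_\infty\leq C\sup_j\|\chi_jz\|_\infty
\leq C\sup_j\|\Psi(\chi_jz)\|_\infty+C\lambda^{-\frac16}\|z\|_\infty.
$$
The last term is absorbed for large $q$, whence
$\|z\|_{L^4(I;L^\infty)}\leq C\lambda^{3/8}E$. Summing the fourth powers over the
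intervals costs a factor $C\lambda^{1/12}$, and
$\frac38+\frac1{12}=\frac12-\frac1{24}$.\hfill\rule{2.1mm}{2.1mm}

\end{document}
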